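\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\GFF}{GFF}
\DeclareMathOperator{\FGF}{FGF}
\DeclareMathOperator{\Piv}{Piv}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\newcommand{\eps}{\epsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
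\newcommand{\LW}{\mathcal{W}}
\newcommand{\LR}{\mathcal{R}}

\begin{document}

\title{Level Sets of Fractional Gaussian Field:\\ Convergence to the Level Lines of $\GFF$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the level sets of the planar fractional Brownian field as its Hurst index tends to zero. We show that they converge in probability, in the quad-crossing sense, to the $\SLE_4$-type level lines of the whole-plane Gaussian free field. This answers a question of Lodhia, Sheffield, Sun and Watson. We also show that the crossing heights of the field converge, although its pointwise variance diverges.
\end{abstract}

\tableofcontents

\section{Introduction}

The fractional Gaussian field $\FGF_s$ is obtained by applying $(-\Delta)^{-s/2}$ to white noise. In the plane, $\FGF_{1+H}$ with $H\in(0,1)$ is the fractional Brownian field of Hurst index $H$. It is continuous, so it has level sets in the ordinary sense. The field $\FGF_1$ is the Gaussian free field ($\GFF$). It is only a distribution, but Schramm and Sheffield \cite{SS09,SS13} constructed its level lines as limits of lattice contours, and these lines are $\SLE_4$ curves.

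Lodhia, Sheffield, Sun and Watson \cite[Section 13.1, Question 1]{LSSW} asked whether the two notions are compatible: do the level sets of $\FGF_{1+H}$ converge to those of the $\GFF$ as $H\to0$? As they point out, the former have Hausdorff dimension $2-H$, whereas $\SLE_4$ has dimension $3/2$.

In this paper we answer the question affirmatively. We record a level set through its macroscopic connected subsets, that is, through the quads which it crosses. In this sense it converges in probability to the family of level lines of the $\GFF$ with the same height (Theorem \ref{thm::levelsets}). In particular, every level line of the $\GFF$ is a Hausdorff limit of connected pieces of fractional level sets (Corollary \ref{cor::arcs}). The heights at which the excursion sets stop crossing a quad converge as well (Theorem \ref{thm::heights}).

\subsection{Convergence of level sets}

Let $h$ be a whole-plane $\GFF$, with covariance $-\log|z-w|$ on test functions of integral zero, and set $\lambda=\pi/2$. Let $h_H$ be the continuous centered Gaussian field with
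\[\E\left[(h_H(z)-h_H(w))^2\right]=|z-w|^{2H}/H.\]
It is a constant multiple of $\FGF_{1+H}(\R^2)$. We fix the additive constants by requiring that both fields have integral zero against $e^{-|z|^2}$. Throughout, the fields are coupled in any way such that $(h_H,f)\to(h,f)$ in probability, as $H\to0$, for each test function $f$. For instance, they may be built from the same white noise.

By a \textbf{rhombus} we mean an open rhombus $D$ bounded by edges of the triangular lattice of some dyadic mesh, with two opposite corners $a,b$ marked. Let $\partial_\pm$ be the two boundary arcs between $a$ and $b$, and let $\bb$ be the bounded harmonic function with values $\pm\lambda$ on $\partial_\pm$. In $D$ we write $h=h^D+\hh^D$, where $h^D$ is a zero-boundary $\GFF$ and $\hh^D$ is harmonic. By \cite{SS13}, the field $h^D+\bb$ has a zero level line $\gamma(h^D)$ from $a$ to $b$. It is a measurable function of $h^D$ and its law is $\SLE_4$.

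Modulo constants, $\hh^D$ is independent of $h^D$. The remaining constant has a positive conditional density, because $e^{-|z|^2}$ charges the exterior of $D$. Hence the conditional law of $h^D$ given $\hh^D$ is absolutely continuous with respect to its law. Suppose that $\psi\in C_c^\infty(D)$ is a measurable function of $\hh^D$. By the Cameron--Martin theorem, the curve $\gamma(h^D+\psi)$ is well defined, and its law is absolutely continuous with respect to $\SLE_4$. A \textbf{level line of $h$ at height $u$} is a compact arc of such a curve which lies in an open set where
\[h^D+\bb+\psi=h-u.\]

Fix a homeomorphism $\Psi$ of $\C$. For $s\in(-1,1)$, define the \textbf{quad}
\[Q_s=\Psi\big([-1-s,1+s]\times[-1+s,1-s]\big).\]
A set \textbf{crosses} $Q_s$ if it contains a connected compact subset of $Q_s$ meeting the left and right sides. Crossing becomes harder as $s$ increases. Let $\mathcal C_H^u(s)$ be the event that $\{h_H=u\}$ crosses $Q_s$. Let $\mathcal C^u(s)$ be the event that a level line of $h$ at height $u$ crosses $Q_s$. The latter is understood as an essential union over $(D,\psi)$, so countably many pairs suffice.

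The next theorem gives convergence in the quad-crossing sense of Schramm and Smirnov \cite{SchrammSmirnov}.

\begin{theorem}\label{thm::levelsets}
Fix $u\in\R$ and a homeomorphism $\Psi$. For all $-1<s<t<1$,
\[\lim_{H\to0}\PP\left[\mathcal C^u(t)\setminus\mathcal C_H^u(s)\right]=0
\quad\text{and}\quad
\lim_{H\to0}\PP\left[\mathcal C_H^u(t)\setminus\mathcal C^u(s)\right]=0.\]
In particular, for all but countably many $s$, the indicator of $\mathcal C_H^u(s)$ converges in probability to the indicator of $\mathcal C^u(s)$.
\end{theorem}

\begin{corollary}\label{cor::arcs}
Suppose that $\gamma$ is a level line of $h$ at height $u$, and fix $\eps>0$. With probability tending to one as $H\to0$, the set $\{h_H=u\}$ contains a connected compact set within Hausdorff distance $\eps$ of $\gamma$.
\end{corollary}

These statements concern the whole-plane fields. We do not treat fractional fields with boundary conditions, and we do not parameterize the level sets of $h_H$ as curves.

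\subsection{Convergence of crossing heights}

For a continuous function $f$ and a quad $Q$, define the \textbf{crossing height}
\[U(f;Q)=\sup_\gamma\min_\gamma f,\]
where $\gamma$ ranges over the paths in $Q$ from the left side to the right side. The value of $h_H$ at a point is of order $H^{-1/2}$. Its crossing heights nevertheless converge without rescaling.

\begin{theorem}\label{thm::heights}
Fix a homeomorphism $\Psi$. For all but countably many $s$, the height $U(h_H;Q_s)$ converges in probability, as $H\to0$, to a finite random variable determined by $h$.
\end{theorem}

\subsection{Relation to earlier work and outline}

Convergence of contours to $\SLE_4$ is known for several nearest-neighbor lattice fields: the discrete $\GFF$ \cite{SS09,SS13}, Ginzburg--Landau fields \cite{Miller} and, according to a recent preprint, uniform real Lipschitz surfaces \cite{Lipschitz}. These fields have a local Markov property, which $h_H$ lacks. The limit $H\to0$ has been studied for the field itself and for its multiplicative chaos \cite{NR,HN}. For fixed $H>0$, simulations indicate that the contours are not $\SLE$ curves \cite{Pose}. We are not aware of an earlier proof even of the tightness of $U(h_H;Q)$. For the discrete $\GFF$ on $\Z^2$, tightness of crossing heights with explicit tails is proved in \cite{FangXu}. Lemma \ref{lem::tight} below is a soft version for the triangular lattice.

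We compare $h_H$ with the lattice approximation of $h$, without proving a height gap for $h_H$. The comparison first holds up to a constant error in height, and we then show that no positive constant can be optimal. Improving an optimal constant by means of shortcuts is the strategy of Gwynne and Miller for the uniqueness of the Liouville quantum gravity metric \cite{GM}. We measure the effect of the shortcuts by a differential inequality in the manner of Aizenman and Grimmett \cite{AG}. Our use of the Efron--Stein inequality is similar to that in \cite{GMlocal}. The paper is organized as follows.
\begin{itemize}
\item In Section \ref{sec::prelim}, we recall the theorem of Schramm and Sheffield and build all fields from one white noise.
\item In Section \ref{sec::apriori}, we write the fractional field as an average of mollifications of the $\GFF$ over many scales. This gives the comparison up to a constant.
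\item In Section \ref{sec::enhancement}, we add sparse shortcuts, which use the fractional field, to the lattice field. We show that they are worth a fixed gain in height. The symmetry $h\mapsto-h$ guarantees that useful shortcuts exist.
\item In Section \ref{sec::convergence}, we remove the constant and prove Theorems \ref{thm::levelsets} and \ref{thm::heights}.
\end{itemize}

\section{Lattice and white noise approximations}\label{sec::prelim}

\subsection{Paths and circuits}

A \textbf{circuit} is a Jordan curve. A circuit in an annulus is required to surround the hole. We use planar duality in the following form. A relatively open subset of a quad contains a path between two opposite sides if and only if its complement contains no continuum joining the other two sides. The same holds in an annulus, for circuits and for continua joining the two boundary circles. In particular, $U(f;Q)$ is the infimum of $\max_\gamma f$ over paths in $Q$ from top to bottom. Define
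\[\tp(f;S,\eps)=\sup\{\min\nolimits_\gamma f:\ \gamma\text{ is a path in }S\text{ of diameter at least }\eps\}.\]
If $\tp(f;S,\eps)<v$, then every closed annulus in $S$ of width at least $\eps$ contains a circuit on which $f<v$.

\begin{lemma}\label{lem::reroute}
Suppose that $\gamma$ is a path between two connected sets $A_1,A_2$, and that $C_1,\dots,C_k$ are circuits, none of which surrounds $A_1$ or $A_2$. Then there is a path from $A_1$ to $A_2$ in $\bigcup_iC_i\cup(\gamma\setminus\bigcup_i\inte(C_i))$.
\end{lemma}
\begin{proof}
Replace the part of $\gamma$ between its first and last visits to the closure of $\inte(C_k)$ by an arc of $C_k$. If an endpoint of $\gamma$ lies in $\inte(C_k)$, the corresponding set $A_i$ meets $C_k$, and we end the arc there. Then use induction on $k$.
\end{proof}

\subsection{Contours of the lattice field}

Let $D$ be a rhombus and let $\delta$ be a small dyadic mesh. Let $h^{D,\delta}$ be the projection of $h^D$, for the Dirichlet inner product, onto the continuous functions which vanish on $\partial D$ and are affine on each lattice triangle. Let $\bb^\delta$ be the interpolated discrete harmonic function with boundary values $\pm\lambda$. For a smooth function $\psi$, let $\psi^\delta$ be the interpolation of its values at the vertices.

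\begin{proposition}\label{prop::SS}
Fix $\psi\in C_c^\infty(D)$. As $\delta\to0$, the chordal zero contour of $h^{D,\delta}+\bb^\delta+\psi^\delta$ converges in probability to $\gamma(h^D+\psi)$, uniformly up to reparameterization.
\end{proposition}
\begin{proof}
Suppose that $f_\delta\to f$ in probability and that the laws converge in total variation. By Lusin's theorem, $\Gamma(f_\delta)\to\Gamma(f)$ in probability for every measurable $\Gamma$.

For $\psi=0$, the proposition is \cite[Theorem 1.1]{SS13}. There the marked points are midpoints of edges, and the preceding remark allows us to move them by $O(\delta)$. In general, $h^{D,\delta}+\psi^\delta$ is the projection of $h^D+\psi^\delta$, and $\psi^\delta\to\psi$ in Dirichlet norm. We conclude by the Cameron--Martin theorem and the same remark.
\end{proof}

By conditioning, the proposition also holds when $\psi$ is a function of $\hh^D$.

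\begin{lemma}\label{lem::tight}
For compact $S\subset D$ and $\eps>0$, the positive parts of $\tp(\pm h^{D,\delta};S,\eps)$ are tight as $\delta\to0$.
\end{lemma}
\begin{proof}
There are finitely many closed rectangles in $D$ such that every path in $S$ of diameter at least $\eps$ crosses one of them in the short direction. Fix one of them. With positive probability, $\gamma(h^D)$ crosses a slightly longer and thinner rectangle in the long direction \cite[Lemma 2.3]{MW}. Take a countable subgroup of $C_c^\infty(D)$ which is dense for the Dirichlet norm. The event that $\gamma(h^D+\psi)$ makes this crossing for some $\psi$ in the subgroup is invariant under the subgroup. By the zero-one law for Gaussian measures \cite[Section 2.5]{Bogachev}, it has probability one.

Thus finitely many $\psi$ suffice with probability close to one. By Proposition \ref{prop::SS}, for small $\delta$ the rectangle then has a long crossing on which $|h^{D,\delta}|\le\lambda+\max_\psi\|\psi\|_\infty$, again with probability close to one. Every short crossing meets it.
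\end{proof}

\subsection{White noise decomposition}

It suffices to prove our results in one coupling. Indeed, suppose that bounded functions satisfy $\Gamma_H(h_H)\to\Gamma(h)$ in probability in one coupling. Approximate $\Gamma$ in $L^1$ by a bounded continuous function $\tilde\Gamma$ of finitely many pairings $(h,f)$. The quantity $\E|\Gamma_H(h_H)-\tilde\Gamma(h_H)|$ does not depend on the coupling, so the convergence holds in every allowed coupling. The two limits in Theorem \ref{thm::levelsets} transfer in the same way.

Let $W$ be white noise on $\C\times\R$. We call the last coordinate the \textbf{depth}, and we write $r_j=2^{-j}$. Fix a smooth radial function $k\ge0$ supported in $B(0,1/100)$ with $\int k^2=\log2$. Set
\[X_{i,j}(z)=\int_i^j\!\int_\C 2^\tau k(2^\tau(z-y))\,W(dy,d\tau),\qquad X=X_{0,\infty}.\]
With $\vartheta=H\log2$, set
\begin{equation}\label{eqn::abel}
X^H=\int_0^\infty e^{-\vartheta\tau}\,dX_{0,\tau}=\int_0^\infty\vartheta e^{-\vartheta\tau}X_{0,\tau}\,d\tau.
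\end{equation}
Now include the negative depths, with weights $1$ and $e^{-\vartheta\tau}$ respectively, and fix the additive constants. Computing covariances by scaling, we obtain a coupling in which
\[h=X+\Phi_0,\qquad c_Hh_H=X^H+\Phi_H.\]
Here $c_H\to1$, the functions $\Phi_H$ are smooth, and $\Phi_H\to\Phi_0$ locally uniformly in probability.

We will use the standard Gaussian bounds
\begin{equation}\label{eqn::sup}
\PP\Big[\sup_{B(z,3r_j)}|X_{j,j+\ell}|>C\ell\Big]\le C2^{-\ell},\qquad \E\sup_{B(0,R)}|X_{0,\tau}|\le C_R(1+\tau).
\end{equation}
For fixed $z$, the variables
\[Z_j(z)=r_j\sup_{B(z,20r_j)}|\nabla X_{j,j+1}|+\sup_{j\le\tau\le j+1}\ \sup_{B(z,3r_j)}|X_{j,\tau}|,\qquad j\in\Z,\]
are independent and identically distributed, with Gaussian tails.

The next lemma gives a version of the lattice field which depends locally on $W$.

\begin{lemma}\label{lem::local}
Set $M=\lceil H^{-2}\rceil$. If $\delta=\delta(H)$ tends to zero sufficiently fast, there are continuous fields $g=g_H$, linear in $W$, with the following properties.
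\begin{enumerate}
\item[(1)] For integers $0\le j\le M$, the value $(g-X_{0,j})(z)$ is determined by the noise in $B(z,r_j/10)\times[j,\infty)$.
\item[(2)] For each rhombus $D$, we have $(g+\Phi_0)-(h^{D,\delta}+\hh^D)\to0$ locally uniformly in $D$, in probability.
\item[(3)] For $q>0$ and $\ell\ge0$, there exists $K$ such that, for all small $H$, all $0\le j\le M$ and all $z\in B(0,M)$,
\[\PP\left[\tp\big(\pm(g-X_{0,j});B(z,25r_j),r_{j+\ell}\big)>K\right]\le q.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $f$ is smooth, or is $h$ plus a smooth function. Let $f^D$ be its zero-boundary part in $D$, let $f^{D,\delta}$ be the projection of $f^D$, and put $e_D^\delta(f)=f^{D,\delta}-f^D$. We need two facts about the limit $\delta\to0$.
\begin{enumerate}
\item[(a)] If $f$ is smooth, then $e_D^\delta(f)\to0$ locally uniformly. Indeed, the projection of $f-f^\delta$ has Dirichlet norm $O(\delta)$, hence supremum $O(\delta\sqrt{\log(1/\delta)})$. The projection of $f^\delta$ is $f^\delta$ minus the discrete harmonic extension of its boundary values, and this converges to $f^D$.
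\item[(b)] If $D\subset D'$, then $e_{D'}^\delta(h)-e_D^\delta(h)\to0$ locally uniformly in $D$, in probability. Indeed, $h^{D',\delta}-h^{D,\delta}$ is discrete harmonic in $D$. Its variance is a difference of two Green's functions and is locally bounded. It is therefore tight for local uniform convergence, and it converges to $h^{D'}-h^D$ as a distribution.
\end{enumerate}
Take a locally finite cover of $\C$ by rhombi $D_i$ of diameter less than $r_M/20$, and a subordinate smooth partition of unity $(\pi_i)$. Define
\[g=X+\sum_i\pi_i\,e_{D_i}^\delta(X_{M,\infty}).\]
On $D_i$, the field $X+e_{D_i}^\delta(X_{M,\infty})$ is the sum of $X_{0,M}$, a harmonic function and a piecewise affine function. Thus $g$ is continuous, and (1) holds. By (a) and (b), for fixed $M$ and every rhombus $D$, we have $g-X-e_D^\delta(h)\to0$ locally uniformly in $D$ as $\delta\to0$. This is the difference in (2).

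Now let $D$ be a lattice translate of $r_jD_0$, where $D_0$ is a fixed large rhombus. In $D$,
\[g-X_{0,j}=h^{D,\delta}+(X_{j,\infty}-h^D)+o(1).\]
The bracket is continuous and, after rescaling, its law depends neither on $j$ nor on the translate. Lemma \ref{lem::tight} then gives the bound in (3) as $\delta\to0$, with $K$ independent of $j,z,M$. For fixed $M$, only finitely many rhombi are needed. A diagonal choice of $\delta$ gives (2) and (3).
\end{proof}

For the fractional field, set $M'=\lceil\log(1/H)\rceil$ and
\[g'=X_{0,M'}+\int_{M'}^\infty e^{-\vartheta\tau}\,dX_{0,\tau}.\]
By (\ref{eqn::sup}), $g'-X^H\to0$ locally uniformly in probability. The field $g'$ satisfies Lemma \ref{lem::local}(1) for $j\le M'$. Hence a shift of the noise at depths less than $M'$ adds the same function to $g$ and $g'$. Moreover, replacing $W$ by $-W$ changes the signs of both fields.

\section{Comparison up to a constant}\label{sec::apriori}

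\subsection{Circuits at all depths}

Let $\A_j(z)=\{w:2r_j<|w-z|<3r_j\}$. Let $Y_j(z)$ be the infimum of those $y\ge0$ for which $\A_j(z)$ contains both a circuit with $g-X_{0,j}\le y$ and a circuit with $g-X_{0,j}\ge-y$. Set
\[O_j(z)=\sup\{|X_{0,\tau}(w)-X_{0,j}(z)|:\ j\le\tau\le j+1,\ w\in B(z,3r_j)\}.\]

\begin{lemma}\label{lem::sum}
There exists $C$ such that, for small $H$, $z\in B(0,M/2)$ and $1\le m\le M/8$,
\[\PP\Big[\sum_{j=0}^m(Y_j(z)+O_j(z))>Cm\Big]\le C8^{-m}.\]
\end{lemma}
\begin{proof}
\textit{First}, we show that $\PP[Y_j(z)>C\ell]\le C2^{-\ell}$ when $\ell\ge1$ and $j+\ell\le M$. Tile the plane by squares of side $r_{j+\ell}$. Call the square with center $y$ bad if
\[\tp\big(g-X_{0,j+\ell};B(y,25r_{j+\ell}),r_{j+\ell}\big)>K.\]
By Lemma \ref{lem::local}, these events have a bounded range of dependence, and their probabilities are as small as we wish if $K$ is large. A path across $\A_j(z)$ on which $g-X_{0,j+\ell}>K$ meets only bad squares. By the Peierls argument, such a path exists with probability at most $C4^\ell\exp(-c2^\ell)$. Duality, symmetry and (\ref{eqn::sup}) give the claim.
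\medbreak
\textit{Next}, we sum over $j$. The $r_j/10$-neighborhoods of the annuli $\A_j(z)$ are disjoint, so the $Y_j(z)$ are independent. After truncation at $CM/2$, they have a uniformly bounded exponential moment. The truncation changes one of them with probability at most $Cm2^{-M/2}\le C8^{-m}$. Also,
\[O_j(z)\le3\sum_{i=0}^j2^{-i}Z_{j-i}(z).\]
The exponential Markov inequality gives the lemma.
\end{proof}

\subsection{The fractional field along a path}

\begin{proposition}\label{prop::apriori}
There exists a constant $C_0$ with the following property. For all $R,\eps>0$, with probability tending to one as $H\to0$, every path $\gamma\subset B(0,R)$ of diameter at least $\eps$ satisfies
\[\min_\gamma g'\ge\min_\gamma g-C_0,\qquad \max_\gamma g'\le\max_\gamma g+C_0.\]
\end{proposition}
\begin{proof}
By symmetry we only prove the first inequality, and we may replace $g'$ by $X^H$. By a union bound, with probability tending to one, the sum in Lemma \ref{lem::sum} is at most $Cm$ for all integers $m\in[H^{-1/2},M/8]$ and all $z\in r_m\Z^2\cap B(0,R+1)$.

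Let $u=\min_\gamma g$ and $w\in\gamma$. Then $u\le\tp(g;B(0,R),\eps)$, whose positive part is tight. Fix $j_0$ with $6r_{j_0}<\eps$. Given $m$, choose $z\in r_m\Z^2$ within $r_m$ of $w$. For $j_0\le j\le m$, the path meets every circuit in $\A_j(z)$. Hence
\[u-X_{0,\tau}(w)\le Y_j(z)+2O_j(z),\qquad j\le\tau\le j+1.\]
The depths $\tau\le j_0$ contribute a tight amount. Therefore, with probability tending to one, simultaneously for all $\gamma$ and $w$,
\[\int_0^m(u-X_{0,\tau}(w))_+\,d\tau\le3C(m+H^{-1/2}+1)\quad\text{for all real }m\in[0,M/8].\]
Integrating by parts, we get
\[\int_0^{M/8}\vartheta e^{-\vartheta\tau}(u-X_{0,\tau}(w))_+\,d\tau\le3C+o(1).\]
The integral over $\tau>M/8$ tends to zero uniformly, in probability, by (\ref{eqn::sup}). Now apply (\ref{eqn::abel}).
\end{proof}

\begin{corollary}\label{cor::circuits}
For $q>0$ and $\ell\ge0$, there exists $K$ such that the following holds for every $j\ge0$ and $R$, for all sufficiently small $H$ and all $z\in B(0,R)$. With probability at least $1-q$, each annulus $\A_{j+\ell}(w)$ with $w\in B(z,20r_j)$ contains a circuit on which $g-X_{0,j}$ and $g'-X_{0,j}$ are both at most $K$, and a circuit on which they are both at least $-K$.
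\end{corollary}
\begin{proof}
Lemma \ref{lem::local}(3) provides such circuits for $g$. Apply Proposition \ref{prop::apriori} to their subarcs of a fixed diameter, so small that $X_{0,j}$ oscillates by at most one on them with probability close to one.
\end{proof}

\section{Enhancement by shortcuts}\label{sec::enhancement}

\subsection{The enhanced field}

Fix $\mu>0$. The \textbf{data} of this section are two disjoint closed discs $A_1,A_2$, a disc $\Lambda$, an integer $m\ge0$, a number $L$, and a smooth nondecreasing function $F$ which goes from $0$ to $1$ over a bounded interval. Let $\varphi$ be a deterministic continuous function which is $L$-Lipschitz within distance $100$ of $\Lambda$. Set
\[G=\varphi+g-X_{0,m},\qquad G'=\varphi+g'-X_{0,m}.\]
Constants denoted by $C_*$ may depend on the data, whereas $c,C,K$ may not. We always take $H$ small enough, given the data and the finitely many depths involved. All estimates are uniform in $\varphi$.

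Let $\alpha>0$, and take an independent Poisson process of constant intensity in $\Lambda$. We call its points \textbf{marks}. For a mark $x$, let $T_x$ be the supremum of $\min G'$ over the circuits in $\{\alpha/10<|w-x|<\alpha\}$. Let $\beta_x:\C\to[0,1]$ be the translate of a fixed continuous function, equal to one on $B(x,\alpha/40)$ and to zero outside $B(x,\alpha/20)$. Define the \textbf{enhanced field} and its connection height by
\[\hat G=\max\Big(G,\ \max_x\big[(1-\beta_x)G+\beta_x(T_x+\mu)\big]\Big),\qquad V=\sup_\gamma\min_\gamma\hat G,\]
where $\gamma$ ranges over all paths in $\C$ from $A_1$ to $A_2$. We will use three properties.
\begin{enumerate}
\item[(E1)] $V$ is nondecreasing in $G$, in $G'$ and in the set of marks. Adding a constant to $\varphi$ adds the same constant to $V$.
\item[(E2)] $\hat G(z)$ depends only on the marks and on $G,G'$ in $B(z,2\alpha)$.
\item[(E3)] If $G,G'\le v$ on a circuit of diameter greater than $2\alpha$, then $\hat G\le v+\mu$ on it. Indeed, if it meets $B(x,\alpha/20)$, it meets every circuit in the definition of $T_x$.
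\end{enumerate}

Given a level $u$, a point is \textbf{high} if $\hat G>u$ there. For an open ball $B$, let $V^-(B)$ be defined like $V$ but with paths avoiding $B$, and let $V^+(B)=\sup_\gamma\min_{\gamma\setminus B}\hat G$. Both depend only on $\hat G$ outside $B$, and $V^-\le V\le V^+$. The ball is \textbf{pivotal} if $V^-(B)\le u<V^+(B)$. A ball containing a pivotal ball is pivotal.

Let $\nu=\PP\otimes F'(u)du$, and let $\Piv_j(z)$ be the event that $B(z,r_j)$ is pivotal. We consider it only when $r_j\ge20\alpha$. Define
\[N_j=4^j\int_\Lambda\nu[\Piv_j(z)]\,dz,\qquad \mm=\E[F'(V)].\]
An event is \textbf{local at $(z,j)$} if it is determined by the noise in $B(z,30r_j)\times[j,\infty)$ and the marks in $B(z,30r_j)$. By (E2) and Lemma \ref{lem::local}(1), for $j\ge m$ it is independent of $\Piv_{j-5}(z)$. The event in Corollary \ref{cor::circuits} is local at $(z,j)$.

Let $\xi_{j,z}$ be the integral of $W$ over $\{1.95r_j<|y-z|<3.05r_j\}\times[j,j+1]$, normalized to have variance one. For $j\ge m$, increasing this Gaussian coordinate by $t$ adds $tf_{j,z}$ to both $G$ and $G'$. Here $f_{j,z}$ is a scaled translate of a fixed function. It takes values in $[0,c_0]$, equals $c_0>0$ on $\A_j(z)$, and is supported in $\{1.9r_j<|w-z|<3.1r_j\}$.

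Let $c_1=\int f_{0,0}$. For compactly supported $\chi:\C\to[0,1]$, the function
\[\chi_j=c_1^{-1}4^j\int\chi(z)f_{j,z}\,dz\]
is a mollification of $\chi$. Let $\mm(\chi_j)$ be the derivative of $\E[F(V)]$ when $\varphi$ is varied in the direction $\chi_j$. Gaussian integration by parts and (E1) give
\begin{equation}\label{eqn::russo}
\mm(\chi_j)=c_1^{-1}4^j\int\chi(z)\,\E[F(V)\xi_{j,z}]\,dz\le\mm.
\end{equation}

\subsection{Pivotal balls}

The next lemma says that the expected number of pivotal balls does not grow with the depth. Define
\[\Reg_j(z,K)=\{Z_{j-i}(z)\le K2^{i/2}\text{ for }1\le i\le j-m\}.\]
On this event, $|\nabla X_{m,j}|\le3K/r_j$ in $B(z,20r_j)$.

\begin{lemma}\label{lem::pivotal}
There exist $C_1$ and $C_*$ such that the following holds with $\mm_j=\mm+C_*r_j$, whenever $r_j\ge20\alpha$.
\begin{enumerate}
\item[(1)] For $j\ge m-5$, we have $N_j\le C_1\mm_j$.
\item[(2)] For each $q>0$, there exist $K,q'>0$, independent of the data, with the following property. If $j\ge m$ and each event $E(z)$ is local at $(z,j)$ with probability at least $1-q'$, then
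\[4^j\int_\Lambda\nu\big[\Piv_{j-5}(z)\setminus(E(z)\cap\Reg_j(z,K))\big]dz\le q\,\mm_j.\]
\end{enumerate}
None of the constants depends on $\alpha$ or on the intensity of the marks.
\end{lemma}
\begin{proof}
\textit{First}, we bound the integral in (2). Put $q_0=q'$ and $q_i=\PP[Z_0(0)>K2^{i/2}]$ for $i\ge1$. The variable $Z_{j-i}(z)$ is independent of $\Piv_{j-i-5}(z)$, which contains $\Piv_{j-5}(z)$. So the left-hand side in (2) is at most
\begin{equation}\label{eqn::decouple}
\sum_{i=0}^{j-m}4^{i+5}q_iN_{j-i-5}.
\end{equation}
The sum $\sum_i8^{i+5}q_i$ tends to zero as $q'\to0$ and $K\to\infty$. Thus (2) follows from (1).
\medbreak
\textit{Next}, we prove (1). Choose $q',K$ so that $\sum_i8^{i+5}q_i\le1/2$. Let $E(z)$ be the event that $|\xi_{j,z}|\le K'$ and that the circuits of Corollary \ref{cor::circuits} exist with $\ell=0$ and constant $K'$. Take $K'$ so large that $\PP[E(z)]\ge1-q'$. Take $j_0\ge m$ so large that $Lr_{j_0}\le1$ and that $6r_{j_0}$ is less than the diameters of $A_1,A_2$ and their distance. Let $j\ge j_0$.

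Suppose that $\Piv_j(z)\cap E(z)\cap\Reg_j(z,K)$ holds. Every circuit in $\A_j(z)$ has a high point, because a path which is high outside $B(z,r_j)$ must enter this ball. It also has a point which is not high, by Lemma \ref{lem::reroute}. Using (E3), we get
\[|u-(\varphi+X_{m,j})(z)|\le C.\]
Now set $\xi_{j,z}$ equal to a large constant $K''$. A circuit in $\A_j(z)$ becomes high, so $V>u$ by Lemma \ref{lem::reroute}. If we set it equal to $-K''$ instead, some circuit has no high point, so $V\le u$. Therefore
\[\nu[\Piv_j(z)\cap E(z)\cap\Reg_j(z,K)]\le\E\big[F(V|_{\xi_{j,z}=K''})-F(V|_{\xi_{j,z}=-K''})\big]\le C\,\E[F(V)\xi_{j,z}].\]
The last step uses monotonicity in $\xi_{j,z}$ and integration by parts. By (\ref{eqn::russo}) with $\chi=1_\Lambda$, the quantity $N_j$ is at most $C\mm$ plus (\ref{eqn::decouple}). For $j<j_0$, we use $N_j\le4^j|\Lambda|$. Induction on $j$ gives $N_j\le2C\mm+C_*r_j$.
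\end{proof}

\subsection{Determination by the coarse noise}

Let $\LW_j$ be the $\sigma$-algebra generated by the noise of depth less than $j$.

\begin{lemma}\label{lem::coarse}
Suppose that $m=0$ and that there are no marks. Suppose that, with probability at least $1-q$, some circuit in $\Lambda$ surrounds $A_1\cup A_2$, stays at distance at least one from $\partial\Lambda$, and satisfies $F(G)=0$. Then, for all large $j$ and all sufficiently small $H$,
\[\E\big[\Var(F(V)\mid\LW_j)\big]\le q+C_*j^{-1/3}.\]
\end{lemma}
\begin{proof}
Put $\sigma(z)=F(V^+)-F(V^-)$, where $V^\pm=V^\pm(B(z,r_j))$. By Lemma \ref{lem::pivotal},
\begin{equation}\label{eqn::slack}
4^j\int_\Lambda\E[\sigma(z)]\,dz=N_j\le C_*.
\end{equation}

\textit{First}, we show that, for $\theta\in(0,1)$,
\begin{equation}\label{eqn::slacktail}
\PP[\sigma(z)\ge\theta]\le\frac{C_*}{\theta^2j}\E[\sigma(z)]+C8^{-j}.
\end{equation}
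Call an integer $i\in[j/2,j-1]$ good if $Y_i+O_i+Y_{i+1}+O_{i+1}+|\xi_{i,z}|\le K$ at the point $z$. By Lemma \ref{lem::sum} and a Gaussian bound, for suitable $K$ there are at least $j/4$ good integers, except with probability $C8^{-j}$.

Suppose that $i$ is good, and increase $\xi_{i,z}$ by a large constant $K'$. The minimum of $G$ on some circuit in $\A_i(z)$ then exceeds its maximum on some circuit in $\A_{i+1}(z)$. A path entering $B(z,r_j)$ meets the inner circuit, so rerouting it along the outer one does not lower its minimum outside the ball. Thus $\sigma(z)$ has become zero. If it was at least $\theta$ before, it has passed through all values in $(\theta/2,\theta)$. Writing $\partial_i$ for the derivative in $\xi_{i,z}$, we get
\[\PP[\sigma\ge\theta,\ i\text{ good}]\le\frac{C}{\theta}\,\E\big[1_{\{\sigma>\theta/2\}}|\partial_i\sigma|\big].\]
The functions $f_{i,z}$ have disjoint supports. Hence $\partial_iV^\pm\ge0$ and $\sum_i\partial_iV^\pm\le c_0$ almost surely, by (E1). Summing over $i$ gives (\ref{eqn::slacktail}).
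\medbreak
\textit{Next}, tile the plane by squares of side $r_j/10$. Split the noise of depth at least $j$ into one piece for each square contained in $\Lambda$ and one piece for all remaining squares. Resampling the last piece does not change $F(V)$ when the circuit in the statement exists. Resampling a square changes $F(V)$ by at most $\sigma(z)$, for any $z$ in that square. The Efron--Stein inequality gives
\[\E[\Var(F(V)\mid\LW_j)]\le q+C4^j\int_\Lambda\E[\sigma(z)^2]\,dz.\]
Use $\sigma^2\le\theta\sigma+1_{\{\sigma\ge\theta\}}$ with $\theta=j^{-1/3}$, together with (\ref{eqn::slack}) and (\ref{eqn::slacktail}).
\end{proof}

\subsection{Switches}

For $y\in\C$, $r>0$ and an even integer $J$, consider the rectangles
\[S_i=y+r\big([-1-i/J,\,1+i/J]\times[-2+i/J,\,2-i/J]\big),\qquad0\le i\le J.\]
A pair of functions $(f,f')$ has a \textbf{switch} at $y$, of size $r$ and tolerance $\theta$, if the following holds for some $i<J$ and some level $v$. There is a path on which $f\le v$ and a path on which $f'\ge v-\theta$, and one of these paths crosses $S_{i+1}$ horizontally while the other crosses $S_i$ vertically. The two sides on which either path ends are at distance $r/J$ from the rectangle of the other path.

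\begin{lemma}\label{lem::switch}
There exists $J=J(\mu)$ such that, for $0\le j\le j'\le M'$, $y\in B(0,M)$ and small $H$, the pair $(g-X_{0,j},g'-X_{0,j})$ has a switch at $y$ of size $r_{j'}$ and tolerance $\mu/8$ with probability at least $1/4$.
\end{lemma}
\begin{proof}
Let $U_i$ and $U_i'$ be the crossing heights of $S_i$ for the two fields, and put $\theta=\mu/8$. If $U_{i+1}'>U_i-\theta$ for some $i$, duality gives a switch. If $U_{i+1}>U_i'-\theta$ for some $i$, the negatives of the two fields have a switch. If neither happens, then $U_{i+2}\le U_i-2\theta$ for all $i$, and so $U_0-U_J\ge J\theta$.

The rectangles $S_0$ and $S_J$ do not depend on $J$. The oscillation of $X_{j,j'}$ on $B(y,3r_{j'})$ is tight uniformly in $j,j'$. By Lemma \ref{lem::local}(3), the event $U_0-U_J\ge J\theta$ therefore has probability at most $1/2$ for large $J$. We conclude by the symmetry $W\mapsto-W$.
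\end{proof}

\subsection{The gain from the marks}

\begin{proposition}\label{prop::gain}
There exist $\alpha_0,p_0,\eta>0$, depending only on $\mu$, with the following property. Add to the data a Lipschitz function $\chi:\C\to[0,1]$ which vanishes near $A_1\cup A_2$ and within distance one of $\C\setminus\Lambda$. Let $V_0$ be the value of $V$ without marks. Let $V_1$ be its value when $\alpha=\alpha_0r_n$, the marks have intensity $p_04^n$, and $\varphi$ is replaced by $\varphi-\eta(\chi_n-1/2)$. Then, for all large $n$ and all sufficiently small $H$,
\[\E[F(V_1)]\ge\E[F(V_0)]-C_*r_n.\]
\end{proposition}
\begin{proof}
Let the intensity be $p4^n$ with $p\le p_0$, and let $V^x$ be the value of $V$ after adding a mark at $x$. By the perturbation formula for Poisson processes \cite[Chapter 19]{LP},
\[\frac{\partial}{\partial p}\E[F(V)]=\pp:=4^n\int_\Lambda\nu[V\le u<V^x]\,dx.\]
We will prove that
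\begin{equation}\label{eqn::key}
\mm(\chi_n)\le\tfrac12\mm_n+C_2\,\pp,
\end{equation}
with $C_2$ depending only on $\mu$. Apply this to $\varphi-(p/C_2)(\chi_n-1/2)$, whose Lipschitz constant is bounded uniformly in $n$. Along this family, the total derivative of $\E[F(V)]$ in $p$ is
\[\pp-\big(\mm(\chi_n)-\mm/2\big)/C_2\ge-C_*r_n.\]
The proposition follows with $\eta=p_0/C_2$. It remains to prove (\ref{eqn::key}).
\medbreak
\textit{First}, we pass to pivotal balls. Write $\xi=\xi_{n,z}$ and
\[\Omega(z)=\{V\le u\}\cap\Piv_{n-2}(z).\]
The event $\Piv_{n-2}(z)$ does not depend on $\xi$, and outside it neither does $1_{\{V\le u\}}$. Therefore
\[\E[F(V)\xi]=-\int_{\Omega(z)}\xi\,d\nu\le K_0\,\nu[\Omega(z)]+\E\big[|\xi|1_{\{|\xi|>K_0\}}\big]\,\nu[\Piv_{n-2}(z)].\]
By (\ref{eqn::russo}) and Lemma \ref{lem::pivotal}(1), we can fix $K_0$ so that
\begin{equation}\label{eqn::toomega}
\mm(\chi_n)\le\tfrac14\mm_n+\frac{K_0}{c_1}4^n\int\chi(z)\nu[\Omega(z)]\,dz.
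\end{equation}

Put $q=c_1/(40K_0)$. To \textbf{discard} a part of $\Omega(z)$ means to remove a subset whose contribution to $4^n\int\chi(z)\nu[\,\cdot\,]dz$ is at most $q\mm_n$. We will do so at most ten times. By Lemma \ref{lem::pivotal}(2), we may discard the failure of any event which is local at $(z,n)$ and has probability at least $1-q'$. Until the final step, we put the origin at $z$ and measure lengths in units of $r_n$. For large $n$, the discs $A_1,A_2$ lie outside $B(0,30)$.
\medbreak
\textit{Second}, we control the level. Choose $p_0$ so that $B(0,30)$ contains a mark with probability at most $q'/2$. After discarding, there are no marks in $B(0,30)$, the event $\Reg_n(z,K)$ holds, and so does the event of Corollary \ref{cor::circuits} with $\ell=0$.

On $\Omega(z)$ there are high paths $P_1,P_2$ from $A_1,A_2$ to $\partial B(0,4)$. The path $P_1$ meets the circuits around its endpoint, which bounds $u$ from above. The ball $\overline{B(0,4)}$ cannot be covered by the interiors of small high circuits, by Lemma \ref{lem::reroute} and $V\le u$. This bounds $u$ from below. Hence
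\begin{equation}\label{eqn::level}
|u-\varphi-X_{m,n}|\le K_1\quad\text{on }B(0,20).
\end{equation}
\medbreak
\textit{Third}, we find a ball on $P_1$ which is not pivotal. Let $x_i(\rho)$ be the first point of $P_i$ on $\partial B(0,\rho)$. Let $\eps_1=2^{-\ell_1}$, and suppose that $B(x_1(\rho),\eps_1/2)$ is pivotal for all $\rho\in[5,6]$. The centers of pivotal balls of radius $\eps_1$ then occupy area at least $c\eps_1$ in $B(0,7)$. By Markov's inequality and Fubini's theorem, this case contributes at most
\[C\eps_1N_{n+\ell_1}\le CC_1\eps_1\mm_n.\]
We fix $\eps_1$ small and discard it. Otherwise, choose $\rho_1\in[5,6]$ such that, with $x_1=x_1(\rho_1)$, the ball $B(x_1,\eps_1/2)$ is not pivotal. Since $V\le u$, this means $V^+(B(x_1,\eps_1/2))\le u$. Put $B_1=B(x_1,\eps_1/100)$.
\medbreak
\textit{Fourth}, we add a ball on $P_2$. Let $\eps_2=2^{-\ell_2}\le\eps_1/100$. Suppose that, for every $\rho\in[\rho_1-\eps_1/200,\rho_1]$, some path from $A_1$ to $A_2$ is high outside $B_1\cup B(x_2(\rho),\eps_2/2)$.

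Put $i=n+\ell_1+4$. After discarding, the event of Corollary \ref{cor::circuits} holds with $\ell=\ell_1+4$, and $|\xi_{i,y}|$ is bounded for all $y\in(\eps_1/100)\Z^2\cap B(0,7)$. These bounds depend on $\eps_1$ but not on $\eps_2$. Take such a $y$ nearest to $x_1$. By (\ref{eqn::level}), increasing $\xi_{i,y}$ by a constant creates a high circuit around $B_1$. It changes $\hat G$ only in $B(x_1,\eps_1/2)$, so we still have $V\le u$.

In the new configuration, all the balls $B(x_2(\rho),\eps_2/2)$ are pivotal, by Lemma \ref{lem::reroute}. So the centers of pivotal balls of radius $\eps_2$ occupy area at least $c\eps_1\eps_2$. The Cameron--Martin density of each of these finitely many shifts is bounded below on the event considered. Hence this case contributes at most
\[C(\eps_1)\,\eps_2N_{n+\ell_2}\le C(\eps_1)\,C_1\eps_2\mm_n.\]
We fix $\eps_2$ small and discard it. We set $\alpha_0=\eps_2/20$, so that $\alpha=\eps_2/20$ in our units. This choice is legitimate because the constants in Lemma \ref{lem::pivotal} do not depend on $\alpha$.

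We are left with a radius $\rho_2\in[\rho_1-\eps_1/200,\rho_1]$, a point $x_2=x_2(\rho_2)$ and a ball $B_2=B(x_2,\eps_2/2)$ such that
\begin{equation}\label{eqn::separated}
\text{no path from $A_1$ to $A_2$ is high outside }B_1\cup B_2.
\end{equation}
In particular, $B_1\cap B_2=\emptyset$. We stop $P_i$ at $x_i$. Both paths now lie outside $B(0,\rho_2)$.
\medbreak
\textit{Fifth}, we find switches. If $j'\ge j+5$, the events of Lemma \ref{lem::switch} are independent at the points of a square grid of mesh $r_j/r_n$. Fix $j-n$ so large that, whatever $j'$ is, with probability at least $1-q'$ every disc of radius $\alpha/40$ in $B(0,7)$ contains the center of such a switch.

After discarding, the gradient of $\varphi+X_{m,j}$ on $B(0,8)$ is bounded by a constant. Fix $j'-n$ so large that a switch has diameter less than $\alpha/100$, and that $\varphi+X_{m,j}$ oscillates by at most $\mu/16$ on it. After discarding again, each of the above discs contains the center of a switch of $(G,G')$ with tolerance $\mu/4$.

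Apply Corollary \ref{cor::circuits} at depth $j'+3$ and discard once more. Each path of a switch meets the small circuits around its points. So, by (\ref{eqn::level}), the level $v$ of each switch satisfies $|v-u|\le K_2$.
\medbreak
\textit{Sixth}, we modify the noise so that one extra mark creates a connection. Let $x_i'$ be the radial projection of $x_i$ onto $\partial B(0,\rho_2-\eps_2/4)$. The $\eps_2/4$-neighborhood of $[x_i,x_i']$ lies in $B_i$, and so $|x_1'-x_2'|\ge10\alpha$. Let $\LR$ be the closed rectangle with axis $[x_1',x_2']$ and half-width $\alpha$. It lies in $B(0,\rho_2-\alpha)$, and its short sides lie in $B_1$ and $B_2$. The segment $[x_i,x_i']$ meets $\LR$ only at $x_i'$, at an angle bounded below in terms of $\eps_2$.

Let $o$ be the center of $\LR$. The \textbf{rung} is the segment through $o$ joining the long sides perpendicularly. The \textbf{ring} is the circle $\partial B(o,\alpha/2)$. They cross at two points. Choose a switch centered within $\alpha/40$ of each crossing point. Within distance $\alpha/10$ of that point, cut and deform the ring and the rung, keeping them disjoint and outside the rectangles of the switch. The two ends of the ring are led to the two sides where the $G'$-path ends, and the two ends of the rung to the two sides where the $G$-path ends. This is possible because the two kinds of ends alternate. Define two sets.
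\begin{itemize}
\item $\Sigma_+$ consists of the segments $[x_i,x_i']$, the part of the axis outside $B(o,\alpha/100)$, and the deformed ring together with the four sides where it ends.
\item $\Sigma_-$ consists of the long sides of $\LR$ and the deformed rung together with the four sides where it ends.
\end{itemize}
The construction can be made so that, for a dyadic constant $\eps<\alpha/10^4$, the following pairs are at distance at least $100\eps$: the sets $\Sigma_+$ and $\Sigma_-$; the set $\Sigma_+$ and the rectangles of the $G$-paths; the set $\Sigma_-$ and the rectangles of the $G'$-paths. After discarding, the event of Corollary \ref{cor::circuits} holds with $2^{-\ell}=\eps$.

We now define a function $b$ which is constant on the squares of $\eps\Z^2$. On squares within $5\eps$ of $\Sigma_\pm$, it equals $\pm K_3$, where $K_3$ is a large multiple of $\mu/4$. On the remaining squares within $5\eps$ of a chosen switch of level $v$, it equals a number $t\in(\mu/4)\Z$ with
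\[u-\mu/2<v+t\le u.\]
Elsewhere it is zero. We take $K_3\ge K_2+\mu$, so that $|t|\le K_3$. Thus $b$ belongs to a finite family of fixed size.

Shift the noise by a suitable multiple of $b$ in the unit layer starting at depth $n+\log_2(1/\eps)$. This adds to $G$ and $G'$ the same function $f$, a weighted average of $b$ over distances less than $\eps$. If the constant $K_3$ is large enough, the new configuration has the following properties.
\begin{enumerate}
\item[(a)] $f\ge0$ outside $B(0,\rho_2)$, and $f\le0$ outside $\LR\cup B_1\cup B_2$.
\item[(b)] Each point of $\Sigma_+$ is surrounded by a circuit of diameter at most $6\eps$ on which $G,G'>u$. Each point of $\Sigma_-$ is surrounded by such a circuit on which $G\le u$.
\item[(c)] $G\le u$ on the two $G$-paths, and $G'>u-3\mu/4$ on the two $G'$-paths.
\end{enumerate}

We claim that $V\le u$ in the new configuration. Suppose that there is a high path from $A_1$ to $A_2$. There are no marks nearby, so by (b) and (c) it avoids the long sides of $\LR$ and a continuum in $\LR$ which joins them. For each short side in turn, replace the part of the path between its first and last visits to that side by a segment of the side. A remaining piece which entered $\LR$ would have to join the two short sides inside $\LR$, which is impossible. By (a), the resulting path contradicts (\ref{eqn::separated}).

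We claim next that $V^x>u$ for every $x\in B(o,\alpha/100)$. The deformed ring, its four sides and the two $G'$-paths contain a closed curve winding once around $x$ in $\{0.3\alpha<|w-x|<0.7\alpha\}$. By (b) and (c), no continuum on which $G'\le u-\mu$ can cross the annulus defining $T_x$. So $T_x+\mu>u$, and the mark makes $B(x,\alpha/40)$ high. This ball covers the gap in the axis. By (a), the path made of $P_1$, the two radial segments, the axis and $P_2$ is now high outside $\Sigma_+$. Lemma \ref{lem::reroute} and (b) give $V^x>u$.
\medbreak
\textit{Finally}, discard the event that the pairing of $W$ with one of the finitely many possible shifts exceeds a large constant in absolute value. Let $\Omega'(z)$ be what remains of $\Omega(z)$. In the original units, the Cameron--Martin theorem and the sixth step give
\[\nu[\Omega'(z)]\le C4^n\int_{B(z,7r_n)}\nu[V\le u<V^x]\,dx.\]
Hence $4^n\int\chi(z)\nu[\Omega(z)]dz\le10q\,\mm_n+C\pp$. Together with (\ref{eqn::toomega}), this proves (\ref{eqn::key}). Every constant chosen in the proof, apart from $C_*$, depends only on $\mu$.
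\end{proof}

\section{Convergence}\label{sec::convergence}

\subsection{Removing the constant}

For disjoint closed discs $A_1,A_2$, let $U(f;A_1,A_2)$ be the supremum of $\min_\gamma f$ over paths from $A_1$ to $A_2$. Define $U_R$ in the same way, using only paths in $B(0,R)$. We call a number $C\ge0$ \textbf{admissible} if
\[\lim_{H\to0}\PP\big[U(g'+\varphi;A_1',A_2')<U_R(g+\varphi;A_1,A_2)-C-\theta\big]=0\]
for all Lipschitz $\varphi$, all $R,\theta>0$, all $A_1,A_2$, and all disjoint closed discs $A_1',A_2'$ containing $A_1,A_2$ in their interiors.

\begin{proposition}\label{prop::zero}
The number $0$ is admissible.
\end{proposition}
\begin{proof}
Proposition \ref{prop::apriori}, applied to short subpaths, shows that $C_0$ is admissible. The infimum $\mu$ of the admissible numbers is also admissible. Suppose that $\mu>0$, and take $\eta$ from Proposition \ref{prop::gain}. We will prove the defining limit with $C=\mu-\eta/2$, which contradicts the minimality of $\mu$.

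Fix $\varphi,R$, the discs and $\theta<1/4$. We may assume that $A_1'\cup A_2'\subset B(0,R)$. Let $\Lambda=B(0,R+4)$. Choose $\chi$ as in Proposition \ref{prop::gain}, equal to one near the closure of $B(0,R+1)\setminus(A_1'\cup A_2')$. For $K\ge\eta$, set
\[\varphi_0=\varphi-K\min\big(1,\dist(\cdot,B(0,R))\big),\qquad\varphi_1=\varphi_0-\eta(\chi_n-1/2).\]
For large $n$,
\begin{equation}\label{eqn::lowered}
\varphi_1\le\varphi-\eta/2\quad\text{outside the interiors of }A_1',A_2'.
\end{equation}
Let $V_0=U(g+\varphi_0;A_1,A_2)$, so that $V_0\ge U_R(g+\varphi;A_1,A_2)$. Let $V_1$ be the enhanced connection height of $(g+\varphi_1,g'+\varphi_1)$, with the marks of Proposition \ref{prop::gain}.

We choose parameters in the order $L_0,K,m,L,n,H$, and we call an event likely if this choice makes its probability as close to one as we wish. By Lemma \ref{lem::local}(3), the event $|V_0|\le L_0$ is likely, uniformly in $K$. It is then likely that both annuli $\{R+1<|z|<R+2\}$ and $\{R+5<|z|<R+6\}$ contain circuits on which $g+\varphi_0<-L_0-2-\eta$.
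\medbreak
\textit{First}, we show that $V_1\ge V_0-2\theta$ is likely. Take an integer $i$ with $|i\theta|\le L_0+1$, and let $F$ rise from $0$ at $i\theta$ to $1$ at $(i+1)\theta$. Put $\bar F_k=\E[F(V_k)\mid\LW_m]$ for $k=0,1$, and fix $q>0$.
\begin{enumerate}
\item[(a)] By Lemma \ref{lem::coarse}, it is likely that $|F(V_0)-\bar F_0|\le q$.
\item[(b)] It is likely that $\varphi_0+X_{0,m}$ is $L$-Lipschitz within distance $100$ of $\Lambda$. On this event, Proposition \ref{prop::gain}, applied conditionally on $\LW_m$, gives $\bar F_1\ge\bar F_0-q$ for large $n$.
\end{enumerate}
So, on a likely event, $V_0\ge(i+1)\theta$ implies $\bar F_1\ge1-2q$. On the other hand,
\[\PP[\bar F_1\ge1-2q,\ V_1\le i\theta]\le2q.\]
The number of values of $i$ depends only on $L_0$ and $\theta$, and $q$ is arbitrary. This proves the claim.
\medbreak
\textit{Next}, we convert an enhanced path into a path for $g'$. Put $u=V_0-3\theta$. It is likely that some path from $A_1$ to $A_2$ is high at level $u$. It stays in $B(0,R+6)$, because of the outer circuit. Call a mark $x$ active if $T_x+\mu>u$. Along the path, $g+\varphi_1>u$ outside the closed discs of radius $\alpha/20$ around the active marks. We thus get a finite chain of discs from $A_1$ to $A_2$, in which consecutive discs either intersect or are joined in $B(0,R+6)$ by a path with $g+\varphi_1\ge u$.

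Enlarge $A_i$ to $A_i'$, and the other discs to radius $\alpha/15$. The marks are finite in number and independent of the fields, and their law does not depend on $H$. So we may apply the admissibility of $\mu$ to all pairs of discs whose enlargements are disjoint. It is therefore likely that there is a path from $A_1'$ to $A_2'$ with $g'+\varphi_1\ge u-\mu-2\theta$ outside the enlarged discs of the active marks.

Each of those discs is surrounded by a circuit on which $g'+\varphi_1>u-\mu$. Apply Lemma \ref{lem::reroute}, and pass to a subpath avoiding the interiors of $A_1',A_2'$. By (\ref{eqn::lowered}), it is likely that
\[U(g'+\varphi;A_1',A_2')\ge U_R(g+\varphi;A_1,A_2)-\mu+\eta/2-5\theta.\]
This event involves none of the auxiliary parameters, so its probability tends to one as $H\to0$.
\end{proof}

\begin{proposition}\label{prop::quads}
Fix $\Psi$, $s<t$ and $\theta>0$. With probability tending to one as $H\to0$, for both choices of sign,
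\[U(\pm h_H;Q_s)\ge U(\pm(g+\Phi_0);Q_t)-\theta,\qquad U(\pm(g+\Phi_0);Q_s)\ge U(\pm h_H;Q_t)-\theta.\]
Moreover, all these crossing heights are tight.
\end{proposition}
\begin{proof}
Tightness follows from Corollary \ref{cor::circuits} and duality.

Fix a Lipschitz function $\varphi$. Choose $\eps$ so small that any path in the $3\eps$-neighborhood of $Q_t$, joining the $3\eps$-neighborhoods of its left and right sides, crosses $Q_s$. Cover these two sides by finitely many very small discs. Apply Proposition \ref{prop::zero} to each left-right pair of discs, with the function
\[\tilde\varphi=\varphi-K\min(1,\dist(\cdot,Q_t)/\eps).\]
With probability tending to one, we obtain a path between the neighborhoods of the two sides on which $g'+\tilde\varphi\ge U(g+\varphi;Q_t)-\theta$. For large $K$, Corollary \ref{cor::circuits} shows that, with probability close to one, no such path leaves the $3\eps$-neighborhood of $Q_t$. Hence, with probability tending to one,
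\[U(g'+\varphi;Q_s)\ge U(g+\varphi;Q_t)-\theta.\]

By symmetry, the same holds for $(-g,-g')$. Apply this with the two coordinates of $\Psi$ exchanged, and use duality. We get the inequalities in which $g$ and $g'$ are exchanged.

Crossing heights are $1$-Lipschitz for the supremum norm. By approximating $\Phi_0$ with finitely many deterministic functions, we may take $\varphi=\pm\Phi_0$. It remains to recall that $g'+\Phi_0-c_Hh_H\to0$ locally uniformly in probability and that $c_H\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm::heights}]
Fix a rhombus $D\supset\Psi([-2,2]^2)$. Write $U_s^H=U(h_H;Q_s)$ and $\tilde U_s^\delta=U(h^{D,\delta}+\hh^D;Q_s)$. In Lemma \ref{lem::local}, the mesh $\delta(H)$ may be arbitrarily small. So Proposition \ref{prop::quads} gives, for $s<t$,
\[\lim_{H\to0}\limsup_{\delta\to0}\PP\big[U_s^H<\tilde U_t^\delta-\theta\ \text{ or }\ \tilde U_s^\delta<U_t^H-\theta\big]=0.\]
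Passing through an intermediate quad, we get $\PP[U_s^H<U_t^{H'}-2\theta]\to0$ as $H,H'\to0$.

The function $e(s)=\limsup_{H\to0}\E[\arctan U_s^H]$ is nonincreasing, and the corresponding lower limit is at least $e(t)$ for every $t>s$. Hence
\[\limsup_{H\to0}\E\big[\arctan U^H_{s-\eps}-\arctan U^H_{s+\eps}\big]\le e(s-\eps)-e(s+2\eps).\]
At a continuity point $s$ of $e$, the right-hand side tends to zero with $\eps$. With tightness, it follows that $U_s^H$ is Cauchy in probability and that $\tilde U_s^\delta$ has the same limit. The latter variables are functions of $h$.
\end{proof}

\subsection{Identification of the level lines}

\begin{proof}[Proof of Theorem \ref{thm::levelsets}]
\textit{First}, we express $\mathcal C_H^u(s)$ through crossing heights. If it holds, then $U(\pm(h_H-u);Q_s)\ge0$ for both signs. If it fails, there is a path from top to bottom on which $h_H-u$ does not vanish, and so one of these two heights is negative.

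Choose $f\in C_c^\infty(\C)$ equal to one on $Q_s$, with integral zero against $e^{-|z|^2}$. Its Cameron--Martin norm for $h_H$ is a multiple of $\|(-\Delta)^{(1+H)/2}f\|_2$, and it stays bounded as $H\to0$. Adding $cf$ to the field adds $c$ to the crossing height. Therefore, uniformly for small $H$,
\begin{equation}\label{eqn::density}
\PP\big[|U(\pm(h_H-u);Q_s)|\le\theta\big]\le C(\Psi)\,\theta.
\end{equation}

In the rest of the proof, fix $s<s_1<s_2<t$, and let $\delta=\delta(H)$.
\medbreak
\textit{Second}, we prove the first limit. It suffices to treat a single pair $(D,\psi)$. Suppose that an arc of $\gamma(h^D+\psi)$ is a level line at height $u$ and crosses $Q_t$. By Proposition \ref{prop::SS} and Lemma \ref{lem::local}(2), outside an event of vanishing probability, an arc of the lattice contour crosses $Q_{s_1}$ and satisfies $|g+\Phi_0-u|\le\theta$. Proposition \ref{prop::quads} then gives $U(\pm(h_H-u);Q_s)\ge-2\theta$. By (\ref{eqn::density}), both heights are positive except with probability $O(\theta)$. Now let $\theta\to0$.
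\medbreak
\textit{Third}, we prove the second limit. Take a rhombus $D\supset\Psi([-2,2]^2)$. Let $\psi_0$ be $\hh^D-\bb-u$ multiplied by a smooth cutoff which equals one near $\Psi([-2,2]^2)$. Put
\[f_0=h^{D,\delta}+\bb^\delta+\psi_0^\delta.\]
Suppose that $\mathcal C_H^u(t)$ holds. By (\ref{eqn::density}), Proposition \ref{prop::quads} and Lemma \ref{lem::local}(2), outside an event of vanishing probability, $Q_{s_2}$ has a crossing $P_+$ on which $f_0>0$ and a crossing $P_-$ on which $f_0<0$. We will attach them to $\partial_+$ and $\partial_-$ without changing the field near
\[Q^\circ=\Psi\big([-1-s_1,1+s_1]\times[-1+s_2,1-s_2]\big).\]
Run $P_+$ from the right side of $Q_{s_2}$ until it reaches the left side of $Q^\circ$. Run $P_-$ from the left side of $Q_{s_2}$ until it reaches the right side of $Q^\circ$.

Let $N_a,N_b$ be the intersections of $\overline D$ with small closed discs around $a,b$. The curve $\gamma(h^D+\psi_0)$ meets $\partial D$ only at $a$ and $b$. Fix $q>0$. By Proposition \ref{prop::SS}, there are deterministic compact arcs $I_a\subset D\cap\partial N_a$ and $I_b\subset D\cap\partial N_b$ such that the following holds with probability at least $1-q$ for small $H$. The positive side of the contour of $f_0$ provides a positive path in $N_a$ from $\partial_+$ to $I_a$, and its negative side provides a negative path in $N_b$ from $\partial_-$ to $I_b$.

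Let $\Sigma_+$ consist of $I_a$, the right side of $Q_{s_2}$, and an arc joining them. Let $\Sigma_-$ consist of $I_b$, the left side of $Q_{s_2}$, and an arc joining them. We take the two arcs deterministic, disjoint, and contained in $D\setminus(Q_{s_2}\cup N_a\cup N_b)$ except for their endpoints.

Let $\beta_\pm\in C_c^\infty(D)$ be nonnegative and equal to one near $\Sigma_\pm$. We choose their supports disjoint, and so close to $\Sigma_\pm$ that the following holds. The support of $\beta_-$ avoids $N_a$, $Q^\circ$ and the part of $Q_{s_2}$ to the right of $Q^\circ$. The support of $\beta_+$ avoids $N_b$, $Q^\circ$ and the part of $Q_{s_2}$ to the left of $Q^\circ$. Put
\[\psi_1=K(\beta_+-\beta_-),\qquad f_1=f_0+\psi_1^\delta.\]
The four paths just constructed keep their signs under $f_1$.

By Lemma \ref{lem::tight}, for large $K$, with probability at least $1-q$ every point of $\Sigma_\pm$ is surrounded by a small circuit in $\{\beta_\pm=1\}$ on which $\pm f_1>0$. By Lemma \ref{lem::reroute}, $P_\pm$ is then connected to $\partial_\pm$ inside $\{\pm f_1>0\}$. Thus the chordal contour of $f_1$ separates $P_+$ from $P_-$.

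Every path from top to bottom in $Q^\circ$ meets both $P_+$ and $P_-$, hence meets the contour. By duality, the contour crosses $Q^\circ$. By Proposition \ref{prop::SS}, outside an event of vanishing probability, $\gamma(h^D+\psi_0+\psi_1)$ has an arc which crosses $Q_s$ and stays in a small neighborhood of $Q^\circ$. There $\psi_1=0$ and $h^D+\bb+\psi_0=h-u$, so this arc is a level line at height $u$. Since $q$ is arbitrary, the second limit follows.
\medbreak
\textit{Finally}, the function $s\mapsto\PP[\mathcal C^u(s)]$ is monotone. At each of its continuity points, the two limits give the convergence of the indicators.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor::arcs}]
By the Schoenflies theorem, $\gamma$ is the image of a horizontal segment under a homeomorphism of $\C$. Rescaling the coordinates, we find $\Psi$ and a rational $t>0$ with two properties. The arc $\gamma$ runs along the axis of $Q_t$ and slightly beyond both its ends. Every connected compact subset of $Q_0$ joining the left and right sides is within Hausdorff distance $\eps/2$ of $\gamma$.

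After a small perturbation of $\Psi$, the arc still crosses $Q_t$, and the second property holds with $\eps$ in place of $\eps/2$. We may therefore take $\Psi$ from a fixed countable dense family of homeomorphisms. Finitely many pairs $(\Psi,t)$ suffice with probability close to one. Apply Theorem \ref{thm::levelsets} to each of them.
\end{proof}

\end{document}
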